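# Foulkes' conjecture in a nearly linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foulkes conjectured in 1950 that $S^a(S^bV)$ embeds in $S^b(S^aV)$ whenever $a\le b$. For general $a$, the best known range was $b\ge a(a-1)$. We prove the conjecture for $b\ge a(\log a)^{O(1)}$, uniformly in $\dim V$. We also prove that the canonical Foulkes–Howe map is injective on every isotypic component whose partition has at most $b-4a$ boxes below the second row.

## 1. Introduction

We work over $\mathbb C$. Write $S^k$ for the symmetric power, $h_k$ for its character, and $s_\lambda$ for the character of the Schur functor $S_\lambda$. Foulkes' conjecture [F] says that $h_b[h_a]-h_a[h_b]$ is Schur positive for $a\le b$.

Kahle and Michałek [KM] name this conjecture as a target for their lattice point formulas. Those formulas, and the asymptotics completed by Kuppel [Ku], fix the outer exponent. Foulkes' conjecture requires control as the outer exponent grows.

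**Previous results.** The conjecture is known for $a=2$ [Th], $a=3$ [DS], $a=4$ [MN, M], $a=5$ [CIM] and $a=6$ [O2]. Brion proved it for $b$ large in terms of $a$ [B1], and gave a bound depending on $\dim V$ [B2]. The best general result, from September 2026, covers $b\ge a(a-1)$ [O1]. For individual partitions, the inequality is known for two-row shapes (Hermite reciprocity) and for shapes with few boxes below the first row [BP].

**New results.**

**Theorem A.** *There is an absolute constant $C$ such that $h_b[h_a]-h_a[h_b]$ is Schur positive whenever $a\ge2$ and*
$$b\ \ge\ C\,a\,(\log a)^{5000}.$$

Thus the exponent of $a$ drops from $2$ to the conjectured value $1$, up to logarithms. Among the roughly $\frac12X\log X$ pairs $a\le b$ with $ab\le X$, only $O(X\log\log X)$ lie outside this range. So Foulkes' conjecture holds for almost all pairs, ordered by degree. The quadratic range has density $2/3$.

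The Foulkes–Howe map sends a polynomial $T$ of degree $a$ on $S^bV$ to $T(v_1\cdots v_b)$. It is an equivariant map $S^a(S^bV^*)\to S^b(S^aV^*)$.

**Theorem B.** *Let $a\ge2$ and $\lambda\vdash ab$. If $\lambda_3+\lambda_4+\cdots\le b-4a$, then the Foulkes–Howe map is injective on the $\lambda$-isotypic component.*

The exponent $5000$ is not optimized, and Theorem A improves on $a(a-1)$ only for very large $a$. Theorem B has no hidden constants. We do not prove the full conjecture, nor that the canonical map is injective throughout the range of Theorem A.

**Method.** We treat each $\lambda$ separately. After Theorem B (§2), we may assume that $\lambda$ has many boxes below its second row. For *thin* $\lambda$ (§3), both multiplicities are compared with the same multiplicity in a polynomial ring, and we compare the two errors. For *thick* $\lambda$ (§§4–5), we construct highest weight vectors that survive symmetrization. This gives a one-sided, uniform version of the principle in [KM] that a symmetric power receives a $1/N!$ share of the tensor power.

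**Notation.** Write $\langle f\rangle_\lambda$ for the coefficient of $s_\lambda$ in $f$, and $f\le g$ if $g-f$ is Schur positive. Fix $a$, and put
$$R(\lambda)=\langle h_a[h_b]\rangle_\lambda,\qquad B(\mu)=\langle h_N[h_a]\rangle_\mu\quad\text{for }|\mu|=aN .$$
We must show $R(\lambda)\le B(\lambda)$. By Pieri's rule we may assume that $\lambda$ has at most $a$ rows. Put
$$w=\lambda_2+\lambda_3+\cdots,\qquad \tau=\lambda_3+\lambda_4+\cdots.$$

## 2. The canonical map

Call a form *split* if it is a product of vectors. The kernel $K_b$ of the Foulkes–Howe map consists of the degree $a$ polynomials on $S^bV$ that vanish on split forms. We may assume $\dim V\ge2$. Put $q=a-1$.

The following device underlies McKay's propagation theorem [M, I] and [O1].

**Lemma 2.1.**

(a) *The operator $v\cdot\partial_x$ is injective on polynomials homogeneous of degree $d$ in the vector variable $x$ and of degree $e<d$ in $v$. Other variables may be present.*

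(b) *Let $F(u;Q)$ be homogeneous of degree $d$ in $u\in V$ and of degree $k$ in $Q\in S^cV$, where $c\ge d+k$. If $F(u;uP)=0$ for all $u,P$, then $F=0$.*

*Proof.* (a) The operators $v\cdot\partial_x$ and $x\cdot\partial_v$ generate $\mathfrak{sl}_2$, and a lowering operator is injective on positive weight spaces.

(b) Polarize $F$ in $Q$. Then $\prod_i(u\cdot\partial_{x_i})$ kills $F(u;x_1^c,\dots,x_k^c)$. Before the $i$-th operator is applied, the degree in $u$ is $d+i-1<c$. Apply (a). ∎

We use the quadratic bound of [O1] in a slightly weaker form, and recall its proof.

**Proposition 2.2** ([O1]). *If $b\ge a^2$, then $K_b=0$.*

*Proof.* Induct on $a$, the case $a=1$ being clear. Polarize $T\in K_b$, and let $Q=v_1\cdots v_{b-q}$. Since $(t^q+sx^q)Q$ is split for every scalar $s$, we have $T(x^qQ,t^qQ,\dots,t^qQ)=0$. Lemma 2.1(a), for the operators $v_j\cdot\partial_x$, gives $T(x^b,t^qQ,\dots,t^qQ)=0$.

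By induction, $T(x^b,t^qP_1,\dots,t^qP_q)=0$ for all $P_i$. So $\prod_i(t\cdot\partial_{x_i})^q$ kills $T(x^b,x_1^b,\dots,x_q^b)$. As $b-q\ge q^2$, Lemma 2.1(a) gives $T=0$. ∎

Let $\Theta(X;Q)$ be linear in $X\in S^{c-1}V$ and homogeneous of degree $q$ in $Q\in S^cV$. Call $\Theta$ *null in degree $c$* if $\Theta(P;vP)=0$ for all $v\in V$ and $P\in S^{c-1}V$.

**Proposition 2.3.** *If $\Theta$ is null in degree $b\ge4a$, then $\Theta=0$.*

*Proof.* **Step 1.** Let $\Theta$ be null in degree $c\ge3a$. We show that
$$G(x;v_1,v_2;P):=\Theta(xP;v_1v_2P),\qquad P\in S^{c-2}V,$$
vanishes identically.

The function $G$ is linear in $x$ and vanishes for $x=v_1$ and $x=v_2$. Hence $G(x;u+sx,u;P)=0$ for $s\neq0$, and so $G(x;u,u;P)=0$.

Suppose $G\ne0$. Let $G_m(x,\xi;u;P)$ be the lowest nonzero term in $\xi$ of $G(x;u+\xi,u;P)$. It has degree $m\ge1$ in $\xi$, degree $2q-m$ in $u$, and degree $a$ in $P$.

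For $v_i=u+s_i\xi$ we have $\sum_{\rm cyc}(s_1-s_2)v_3=0$. Linearity of $\Theta$ in its first argument gives
$$\sum_{\rm cyc}(s_1-s_2)\,G(x;v_1,v_2;v_3P')=0 .$$
The terms of degree $m+1$ in the $s_i$ give
$$G_m(x,\xi;u;uP')\sum_{\rm cyc}(s_1-s_2)^{m+1}=0 .$$
The last sum is a nonzero polynomial, since $m\ge1$. As $c-2\ge(2q-m)+a$, Lemma 2.1(b) gives $G_m=0$, a contradiction.

**Step 2.** Step 1 says that $(X;Q)\mapsto\Theta(xX;v_1Q)$ is null in degree $c-1$. Apply this $q$ times, starting from $c=b$. With $e=b-a$, we obtain
$$\Theta(gP;v_1\cdots v_aP)=0\qquad(g\in S^qV,\ P\in S^eV).\tag{1}$$

We claim that the tensors $gP\otimes P^q$ span $S^{e+q}V\otimes S^q(S^eV)$. On $\operatorname{Proj}\operatorname{Sym}V$, let $\mathcal M$ be the kernel of $S^eV\otimes\mathcal O\to\mathcal O(e)$. There is an exact sequence
$$0\to S^a\mathcal M(q)\to S^a(S^eV)\otimes\mathcal O(q)\to S^q(S^eV)\otimes\mathcal O(e+q)\to0 .$$
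The defining sequence of $\mathcal M$ shows that it is $1$-regular. Regularity of vector bundles on projective space is subadditive under tensor products [La, Prop. 1.8.9]. So $S^a\mathcal M$ is $a$-regular and $H^1(S^a\mathcal M(q))=0$. This proves the claim.

Now (1) gives $\Theta(X;v_1\cdots v_aQ)=0$ for all $X,Q$. Applying Lemma 2.1(b) $a$ times, with $d=0$, gives $\Theta=0$. ∎

**Proof of Theorem B.** Choose a basis $e_i$ of $V$. Grade polynomials on $S^bV$ by the torus that scales $e_3,e_4,\dots$ simultaneously, and call this the *tail degree*. An irreducible module of type $\lambda$ contains a vector of tail degree $\tau$. We show by induction on $t$ that $K_b$ has no nonzero element $T$ of tail degree $t$ when $b\ge4a+t$.

If $t=0$, then $T$ depends only on the binary part of a form. Binary forms split, so $T=0$.

If $t>0$ and $T\ne0$, there is $z\in\{e_3,e_4,\dots\}$ for which $\Theta(X;Q)=dT_Q(zX)$ is nonzero. By Proposition 2.3,
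$$\Theta(P;vP)=\tfrac{d}{ds}T\big((v+sz)P\big)\big|_{s=0}$$
is a nonzero polynomial. It vanishes for split $P$. One of its coefficients in $v$ is therefore a nonzero element of $K_{b-1}$ of tail degree less than $t$. This contradicts the induction hypothesis. ∎

**Standing assumptions.** From now on put
$$L=\lceil\log a\rceil,\qquad H=L^{100},\qquad Y=aH^{15},\qquad \Pi=\prod_{i\ge3}\Big(1+\frac{\lambda_i}Y\Big).$$
Proposition 2.2 handles bounded $a$, by the choice of $C$, and also $b\ge a^2$. Theorem B handles $\tau\le b-4a$. So it suffices to prove $R(\lambda)\le B(\lambda)$ when
$$a\text{ exceeds an absolute constant},\qquad aH^{50}\le b\le a^2,\qquad \tau\ge b/2 .$$
We use the largeness of $a$ without further comment. Call $\lambda$ *thin* if $w\Pi<Y^2$, and *thick* otherwise.

## 3. Thin partitions

Let $\lambda$ be thin, and put $\nu=(\lambda_2,\lambda_3,\dots)\vdash w$. Then $\nu\supseteq(2,2)$. Since $\Pi\ge\tau/Y$,
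$$w\le 2Y^3/b\le 2a^2/H^5.\tag{2}$$

For a partition $\mu$ with $m_i$ parts equal to $i$, let $M_\mu$ denote the module $\bigotimes_iS^{m_i}(S^iW)$, where $\dim W\ge w$. We use the same symbol for its character. Define two series.

- $\mathcal F$ is the sum of $M_\mu$ over all $\mu$ with parts in $[2,a]$.
- $\mathcal E_k$ is the sum of $M_\mu$ over all $\mu$ with at least $k$ parts, all in $[1,a]$.

Thus $\mathcal E_0=\sum_{e\ge0}h_e\mathcal F$.

**Lemma 3.1.** $\ B(\lambda)-R(\lambda)\ \ge\ a^{-1}\langle s_{(a,2)}\mathcal F\rangle_\nu-\langle\mathcal E_b\rangle_\nu$.

*Proof.* Write $V=\mathbb Ct\oplus W$. Let $U\cong W^*$ act by $t\mapsto t$ and $x\mapsto x+\varphi(x)t$ for $x\in W$. Then $(S_\lambda V)^U=S_\nu W$.

Setting $t^a=1$ identifies $S^b(S^aV)$ with the polynomials of degree at most $b$ in
$$P=\operatorname{Sym}(S^1W\oplus\dots\oplus S^aW).$$
The group $U$ translates the generators in $S^1W$ by constants, so their zero locus is a section for the action. Hence $P^U\cong P':=P/(S^1W)$, which has character $\mathcal F$. The quotient of $P$ by its part of degree at most $b$ has character $\mathcal E_{b+1}\le\mathcal E_b$. Therefore
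$$B(\lambda)\ge\langle\mathcal F\rangle_\nu-\langle\mathcal E_b\rangle_\nu .$$

Setting $t=1$ embeds $S^a(S^bV)$ in $\Lambda=((\operatorname{Sym}W)^{\otimes a})^{\mathfrak S_a}$. For $g\in\operatorname{Sym}W$, let $p(g)=\sum_{i=1}^ag^{(i)}$, where $g^{(i)}$ is $g$ placed in the $i$-th tensor factor. By Weyl's theorem [W, II.3], the $p(g)$ with $1\le\deg g\le a$ generate $\Lambda$. As before, $\Lambda^U\cong\Lambda/(p(W))$. This ring is $P'/I$ for an ideal $I$, so
$$R(\lambda)\le\langle\mathcal F\rangle_\nu-\langle I\rangle_\nu .$$

To bound $I$ from below, use the classical trace identity
$$\sum_{\sigma\in\mathfrak S_{\{0,\dots,a\}}}\operatorname{sgn}(\sigma)\prod_{\text{cycles }\gamma\text{ of }\sigma}p\Big(\prod_{i\in\gamma}g_i\Big)=0 .$$
It holds because, by inclusion–exclusion, the left side is a sum over injections from $a+1$ indices into $a$ tensor factors.

Let $x,y$ be the first two basis vectors of $W$. Set $g_3=\dots=g_a=x$, and substitute for $g_0\otimes g_1\otimes g_2$ the highest weight vector
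$$y^2\otimes x\otimes x-xy\otimes x\otimes y-xy\otimes y\otimes x+x^2\otimes y\otimes y .$$
Every term in which $1$ or $2$ lies in the cycle of $0$ becomes zero. The remaining terms involve only power sums of degree at most $a$. So we obtain a highest weight vector $Z\in I$ of weight $(a,2)$.

Let $a/4\le j\le a/2$ and $j'=a+2-j$. Permutations with two cycles all have the same sign. Hence the part of $Z$ that is bilinear in the generators of degrees $j$ and $j'$ is a nonzero multiple of
$$p(x^{j-2}y^2)\,p(x^{j'})-2\,p(x^{j-1}y)\,p(x^{j'-1}y)+p(x^j)\,p(x^{j'-2}y^2).$$
So taking this bilinear part is injective on the module $S_{(a,2)}W$ generated by $Z$.

Let $P'_j\subset P'$ be the subalgebra omitting the generators of degrees $j,j'$. It follows that multiplication $S_{(a,2)}W\otimes P'_j\to I$ is injective. By (2), every partition of size at most $w$ omits one of the pairs $\{j,j'\}$. Summing over $j$ gives $\langle s_{(a,2)}\mathcal F\rangle_\nu\le a\langle I\rangle_\nu$. ∎

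The next lemma extracts a long one-row factor from $\mathcal E_{b-4}$. Lemma 3.3 will show that such a factor costs an exponential amount.

**Lemma 3.2.** *For every partition $\eta\subseteq\nu$,*
$$\langle\mathcal E_{b-4}\rangle_\eta\le a^4\sum_{j\ge b/H}\langle h_j\mathcal E_0\rangle_\eta .$$

*Proof.* Let $z_\alpha$ be the generator of $P$ given by the monomial $x^\alpha\in S^{|\alpha|}W$. Put $u_0=\lceil wH/b\rceil$. For $1\le i\le8w/b$, put
$$D_i=\lceil u_0/i\rceil,\qquad u_i=iD_i\in[u_0,2u_0],\qquad d_i=\lceil u_i/(5L)\rceil .$$
Call $(i,m)$ *admissible* if $b/(40L^2)\le mu_i\le w$. A *packet of degree $i$* is a power $z_\alpha^{D_i}$ with $|\alpha|=i$.

**Step 1.** *Let $\prod z_\alpha^{n_\alpha}$ have weight $\eta$ and at least $b-4$ factors. For some admissible $(i,m)$ and some $k$, it is divisible by a product of $m$ packets of degree $i$, each with $\alpha_k\ge i/(5L)$.*

We discard three sets of at most $b/8$ factors each.

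First discard the factors with $|\alpha|>8w/b$.

Next, thinness gives $\sum_{i\ge3}\min(1,\lambda_i/Y)\le\log_2\Pi\le3\log_2a$. So $\sum_{i>5L}\lambda_i\le5LY\le b/8$. Discard the factors involving a coordinate beyond the first $5L$.

Finally discard the factors with $n_\alpha<u_0/|\alpha|$. Suppose there were more than $b/8$ of them. Choose one uniformly at random, and put $\alpha'=(\alpha_2,\alpha_3,\dots)$. Each value of $\alpha'$ has probability at most
$$\frac{8u_0}b\sum_{i\le a}\frac1i\le\frac{32LHw}{b^2}\le\frac w{Y^2}.$$
So $\alpha'$ has entropy at least $\log(Y^2/w)$.

On the other hand, $\alpha_k$ has mean at most $x=8\lambda_{k+1}/b$, which is zero or at least $a^{-2}$. Comparison with the geometric distribution bounds its entropy by
$$\log(1+x)+x\log(1+1/x)\le\log(1+9Lx)\le\log(1+\lambda_{k+1}/Y).$$
Here we used $x\log(1+1/x)\le\min(1,3Lx)$. Summing over $k\ge2$ gives $\Pi\ge Y^2/w$, contradicting thinness.

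At least $b/2$ factors remain, and at least half of them can be grouped into packets. Each packet has a coordinate $k\le5L$ with $\alpha_k\ge|\alpha|/(5L)$. Since $\sum_{i\le a}1/i\le2L$, some pair $(i,k)$ accounts for at least $b/(40L^2i)$ factors. This proves Step 1.

**Step 2.** Let $\mu$ have at least $b-4$ parts. For admissible $(i,m)$, let $\mu^-$ be $\mu$ with $mD_i$ parts equal to $i$ removed, when this is possible. There are equivariant maps
$$M_\mu\to S^m(S^{u_i}W)\otimes M_{\mu^-}\to S^{md_i}W\otimes S^m(S^{u_i-d_i}W)\otimes M_{\mu^-}.\tag{3}$$
The first sums over all ways to select $m$ groups of $D_i$ factors of degree $i$, and multiplies the forms within each group. The second applies the comultiplication $S^{u_i}\to S^{d_i}\otimes S^{u_i-d_i}$ to each of the $m$ factors, and multiplies the parts of degree $d_i$.

Every nonzero $G\in M_\mu$ of weight $\eta$ survives one of the maps (3). To see this, choose a monomial of $G$ maximizing $\sum n_\alpha\|\alpha\|_2^2$, and apply Step 1. Merge each of its $m$ packets into $z_{D_i\alpha}$. By strict convexity, no other monomial of $G$ contributes to the resulting monomial. So that monomial occurs in the image of $G$ under the first map.

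Now take the coefficient of $x_k^{md_i}$ after the second map. Up to positive scalars, this subtracts $d_i$ from the $k$-th exponent of each merged factor. It is injective on the monomials it does not kill, and it does not kill ours.

Taking the direct sum of the maps (3), we conclude that
$$\langle M_\mu\rangle_\eta\le\sum_{(i,m)}\big\langle h_{md_i}\,h_m[h_{u_i-d_i}]\,M_{\mu^-}\big\rangle_\eta .$$

**Step 3.** Put $u=u_i-d_i$, so $u_0/2\le u\le a/2$. Let $u'$ be the least integer $\ge u$ that is not a part of $\mu^-$. By (2), $u'\le a$. The number $t$ of parts of $\mu^-$ in $[u,u')$ is at most $w/u\le2b/H$. Hence
$$j:=md_i-t\ge\frac b{200L^3}-\frac{2b}H\ge\frac bH>a .$$

Move one degree from $S^{md_i}W$ to each of these $t$ parts. This is injective by Lemma 2.1(a). It preserves the symmetry among equal parts, keeps different sizes different, and leaves the size $u$ unused. Now add $m$ parts equal to $u$, and call the result $\tilde\mu$. Then
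$$h_{md_i}\,h_m[h_u]\,M_{\mu^-}\le h_jM_{\tilde\mu}.$$
The partition $\mu$ is determined by $\tilde\mu$ and $(i,m,u')$. There are at most $a^4$ such triples. Summing over $\mu$ proves the lemma. ∎

**Lemma 3.3.** *If $a/3\le e\le a$, then $h_e\mathcal F\le\frac12\mathcal F$ in all degrees at most $w$.*

*Proof.* Consider the pairs $\{i,e-i\}$ with $e/4\le i<e/2$. A partition of size at most $w$ has at most $12w/a$ parts $\ge a/12$. So, by (2), each such $\mu$ omits at least $a/13$ of the pairs. For each omitted pair,
$$h_eM_\mu\le h_ih_{e-i}M_\mu=M_{\mu\cup\{i,e-i\}} .$$
Each partition on the right arises at most $12w/a$ times. Thus $\frac a{13}h_e\mathcal F\le\frac{12w}a\mathcal F$ in these degrees, and (2) finishes the proof. ∎

**Proposition 3.4.** *If $\lambda$ is thin, then $R(\lambda)\le B(\lambda)$.*

*Proof.* We first show that
$$\langle\mathcal E_b\rangle_\nu\le16\sum_{e_1,\dots,e_4\ge0}\langle s_{(2,2)}h_{e_1}\cdots h_{e_4}\mathcal E_{b-4}\rangle_\nu .\tag{4}$$
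For each set of four tensor positions in $W^{\otimes w}$, consider the projection onto type $(2,2)$ in those positions. These projections are jointly injective on the $\nu$-isotypic component. Indeed, their common kernel on the Specht module of $\nu$ is a submodule, and it is proper because $\nu\supseteq(2,2)$.

Realize $M_\mu\subset W^{\otimes w}$ as the tensors invariant under permutations within parts and among equal parts. It suffices to take one set of four positions from each orbit of this group. Such a set meets at most four parts, and leaves $e_1,\dots,e_4$ positions in them (pad with zeros). The projection lands in
$$(S_{(2,2)}W)^{\oplus2}\otimes\bigotimes_iS^{e_i}W\otimes M_{\mu^-},$$
where $\mu^-$ consists of the other parts. Both $\mu$ and the orbit are determined by $\mu^-$, the $e_i$, and one of the eight compositions of $4$. This proves (4).

By (4) and Lemma 3.2, $\langle\mathcal E_b\rangle_\nu$ is at most $16a^4$ times a sum of at most $a^{12}$ terms of the form
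$$\langle s_{(2,2)}\,h_j\,h_{e_0}\cdots h_{e_4}\,\mathcal F\rangle_\nu,\qquad j\ge b/H .$$
Pieri's rule gives
$$h_j\le h_a^7h_{j-7a},\qquad h_as_{(2,2)}\le s_{(a,2)}h_2,\qquad h_ah_e\le h_{\lfloor(a+e)/2\rfloor}h_{\lceil(a+e)/2\rceil}.$$
Apply the last inequality with $e=2,e_0,\dots,e_4$, and then split large indices. This bounds the coefficient of $\mathcal F$ in each term by $s_{(a,2)}$ times a product of at least $j/a-1$ factors $h_e$ with $a/3\le e\le a$.

Since $j/a\ge H^{49}$, Lemma 3.3 gives
$$\langle\mathcal E_b\rangle_\nu\le32\,a^{16}\,2^{-H^{49}}\langle s_{(a,2)}\mathcal F\rangle_\nu\le a^{-1}\langle s_{(a,2)}\mathcal F\rangle_\nu .$$
Now apply Lemma 3.1. ∎

## 4. Separators

From here on, $h$ denotes a column height. Adding partitions corresponds to taking the union of their columns.

Consider polynomials in vectors $v_1,\dots,v_g\in\mathbb C^a$, and call the indices *positions*. A column with distinct entries $j_1,\dots,j_h$ stands for the determinant $\Delta(v_{j_1},\dots,v_{j_h})$ of the first $h$ coordinates. A *filling* of a diagram stands for the product of its columns. It has *content* $d$ if each position $j$ occurs $d_j$ times.

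The span $\mathcal W(\nu,d)$ of the fillings of shape $\nu$ and content $d$ is the space of highest weight vectors of weight $\nu$ in $\bigotimes_jS^{d_j}\mathbb C^a$. Its dimension is the Kostka number $K_{\nu,d}$. When all $d_j=a$, its symmetric part has dimension $B(\nu)$.

**Lemma 4.1.** *If $\sum d_j=|\nu|$ and every column height is at most $|\nu|/\max d_j$, then a filling of shape $\nu$ and content $d$ exists.*

*Proof.* Let $h_s$ be the column heights. The matrix $(h_sd_j/|\nu|)$ has entries in $[0,1]$ and the required margins. By integrality of network flows, some $0/1$ matrix has the same margins. ∎

**Definition.** Let $M\ge g$. The space $\mathcal W(\nu,d)$ is an *$M$-separator* if there are points $y_1,\dots,y_M$ such that the evaluations at the tuples
$$y_\pi=(y_{\pi(1)},\dots,y_{\pi(g)}),\qquad \pi:[g]\hookrightarrow[M],$$
are linearly independent on it.

The same then holds for generic points. So each tuple has a *delta function* in the space, equal to $1$ there and $0$ at the other tuples. We use three immediate consequences.

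- An $M$-separator is an $M'$-separator for $g\le M'\le M$.
- Multiplying by a further filling preserves the property.
- If $N\le M$, then $M$-separators on sets of positions covering $[N]$ multiply to give an $M$-separator on $[N]$.

**Lemma 4.2.** *Let $\mathcal W(\nu,d)$ be an $M$-separator on $N$ positions, and suppose $K=K_{\mu,(a-d_1,\dots,a-d_N)}>0$. Then*
$$B(\nu+\mu)\ge\max\Big\{\frac K{N!},\ \binom MN\Big\}.$$

*Proof.* Choose $D_1,\dots,D_{N!}$ in the separator such that the matrix $(D_i(v_\pi))_{i,\,\pi\in\mathfrak S_N}$ is generically invertible. Then $F\mapsto(\operatorname{Sym}(FD_i))_i$ is injective on $\mathcal W(\mu,a-d)$, where $\operatorname{Sym}$ denotes symmetrization. This gives the first bound.

For the second, fix $F\ne0$ in that space and take generic $y_1,\dots,y_M$. As $D$ varies, $\operatorname{Sym}(FD)$ takes arbitrary values on the $N$-element subsets of these points. ∎

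### Short columns

**Lemma 4.3.** *Let $T\in\{L^2,H\}$ and $T^2\le M\le a^2$, and let $p$ be a prime in $[T^5,2T^5]$. Let $q_2,\dots,q_T$ be powers of $p$, possibly equal to $1$, and put $Q_i=\max_{h\ge i}q_h$. Suppose that*
$$Q_2Q_3\cdots Q_T\ge T^3M .$$
*Then there is an $M$-separator on $g=T^2$ positions with at most $8T^3(q_h-1)$ columns of each height $h\in[2,T]$, and no other columns.*

*Proof.* We construct a space whose evaluation rank exceeds half the number of tuples, and then square it.

**Cross-ratios.** A *frame* is a list of vectors $\Phi=(\phi_0,\dots,\phi_T)$. For $2\le h\le T$ and $1\le i\le h$, let $\delta_{hi}(y)$ be $\Delta(\phi_1,\dots,\phi_h)$ with $\phi_i$ replaced by $y$. Put
$$A_{\Phi,h}\,y=\Big(\frac{\delta_{hi}(y)}{\delta_{hi}(\phi_0)}\Big)_{i\le h},\qquad\chi_{hi}(y)=\frac{\delta_{hi}(y)\,\delta_{h1}(\phi_0)}{\delta_{h1}(y)\,\delta_{hi}(\phi_0)}.$$
The numerator and denominator of $\chi_{hi}$ are two-column fillings with the same content.

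Use two frames: the first $T+1$ positions, and the next $T+1$. Consider all $\chi_{hi}(v_j)$ with $i\ge2$, for both frames and for $j$ outside the frame. Take the monomials in them with each exponent less than $q_h$, and multiply by the $(q_h-1)$-th power of every denominator. Their span $\mathcal D$ lies in one space $\mathcal W(\nu,d)$, with at most $4T^3(q_h-1)$ columns of height $h$.

For integer points, call a frame *good* if all $\Delta(\phi_1,\dots,\phi_h)$ and $\delta_{hi}(\phi_0)$ are prime to $p$. Then $A_{\Phi,h}\in GL_h(\mathbb Z_p)$. Call a tuple *good* if both its frames are good and all the denominators are prime to $p$. The *code* of a good tuple is the list of residues $\chi_{hi}(v_j)\bmod q_h$.

By Lucas' theorem, the polynomials $\binom xk$ with $k<q_h$ reduce modulo $p$ to a basis of the functions on $\mathbb Z/q_h$. So the evaluation rank of $\mathcal D$ is at least the number of distinct codes.

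**Random points.** Give each of $y_1,\dots,y_M$ first coordinate $1$. Choose the other coordinates independently and uniformly modulo a large power of $p$. The *class* of $y$ is the list of its $i$-th coordinates modulo $Q_i$, for $2\le i\le T$. There are $\Omega=\prod Q_i$ classes.

For a good frame $\Phi$, let $s_\Phi(y)$ be the list of the points $A_{\Phi,h}y\in\mathbb P^{h-1}(\mathbb Z/q_h)$. It determines the class of $y$ and is determined by it.

We show that, with probability greater than $1/2$, the tuple $(y_1,\dots,y_g)$ is good and no other good tuple has its code. By the Schwartz–Zippel lemma, it fails to be good with probability at most $4T^4/p\le4/T$. One of its points shares a class with another $y_l$ with probability at most $gM/\Omega\le1/T$. We exclude these two events.

Let $\Phi$ be one of its frames, and let $\Phi'$ be the corresponding frame of a good tuple $y_\pi$ with the same code. Then
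$$s_{\Phi'}(y_{\pi(j)})=s_\Phi(y_j)\quad\text{for all positions } j\text{ outside the frame}.\tag{5}$$
There are at most $M^{T+1}$ choices for the indices of $\Phi'$. Fix one, and condition on the points of $\Phi$ and $\Phi'$.

If $\gamma_h=A_{\Phi',h}^{-1}A_{\Phi,h}$ is scalar modulo $q_h$ for every $h$, then $s_\Phi=s_{\Phi'}$. In this case (5) forces $\pi(j)=j$ outside the frame.

Otherwise some $\gamma_h$ equals $cI+p^eX$, with $p^e<q_h$ and $X$ nonscalar modulo $p$. Then $s_\Phi(y)=s_{\Phi'}(y)$ implies $Xy\wedge y\equiv0\pmod p$. This is a nonzero quadratic condition, so it has probability at most $2/p$.

Among the indices $j\le g$ outside $\Phi$ and $\Phi'$, we can greedily choose at least $g/4$ for which the sets $\{j,\pi(j)\}$ are disjoint. For prescribed disjoint sets, the equations (5) are independent events. Each has probability at most $2/p$ if $\pi(j)=j$, and at most $1/\Omega$ otherwise. So the probability that such a $\pi$ exists is at most
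$$2^g\,(2/p+M/\Omega)^{g/4}\le2^{-g}.$$

Since $2M^{T+1}2^{-g}=o(1)$, with probability $1-o(1)$ every such $\pi$ fixes all positions outside each frame. As the frames are disjoint, $\pi$ is the identity. By symmetry and averaging, for some choice of points more than half of all tuples are good and have a unique code.

**Squaring.** Let the $y_l$ now be indeterminates. Put $k=\mathbb C(y)^{\mathfrak S_M}$ and $E=\mathbb C(y)^{\mathfrak S_{M-g}}$. The $k$-embeddings of $E$ into $\mathbb C(y)$ correspond to the tuples. So the generic evaluation rank of $\mathcal D\subset E$ is $\dim_k k\mathcal D$, and this exceeds $\frac12[E:k]$.

For $0\ne x\in E$, the form $\operatorname{Tr}_{E/k}(xuu')$ is nondegenerate, so it cannot vanish on $k\mathcal D\times k\mathcal D$. Hence $\mathcal D\cdot\mathcal D$ spans $E$ over $k$. Thus $\mathcal W(2\nu,2d)$ is an $M$-separator. ∎

We record one special case. Take $T=L^2$, $M=a^2$, $q_r=p$ for a single $r\in[L,4L]$, and all other $q_h=1$. This gives an $a^2$-separator on $L^4$ positions with at most $L^{17}$ columns, all of height $r$. Call it a *small separator*.

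### Tall columns

Put $\kappa=L^{22}$ and $c=8L^{47}$.

**Lemma 4.4.** *Let $\nu$ have $\kappa c$ columns, with heights in $[h,2h]$ and at most $a$, where $h\ge H$. Then there is an $a^2$-separator of shape $\nu$ on $g=\lfloor|\nu|/c\rfloor$ positions, with all $d_j\in\{c,c+1\}$.*

*Proof.* We have $c\le\kappa h\le g\le\kappa a$, so such a content $d$ exists. Fix it. We cut the diagram into thin bands and run small separators in all bands at once.

**A degeneration.** Put $m=\lfloor h/L\rfloor$. For $i\in[m]$, *band $i$* consists of the rows congruent to $i$ modulo $m$. A column $C$ has $r_i(C)\in[L,4L]$ cells in band $i$.

Take generic $y_l\in\mathbb C^{4L}$ for $l\le a^2$. Let $p_l(z)$ have coordinate $z^{il}y_{l,u}$ in the $u$-th row of band $i$. Evaluate a filling at $p_\pi(z)$, and expand each column by Laplace's rule along the bands.

The terms are indexed by *distributions*. A distribution assigns a band to each cell, with exactly $r_i(C)$ cells of $C$ assigned to $i$. Its *plan* $(n_{ji})$ counts the cells with entry $j$ assigned to $i$. Its term is a product of minors of the $y$'s, times a sign depending only on the assignment of cells, times $z^{\sum i\,\pi(j)\,n_{ji}}$.

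All plans have the same margins. By the rearrangement inequality, a unique plan $n^\pi$ maximizes the exponent. To obtain it, lay out the positions as consecutive intervals of lengths $d_j$, in increasing order of $\pi(j)$. Lay out the bands as consecutive intervals whose lengths are their numbers of cells. Then $n^\pi_{ji}$ is the length of the overlap.

Call a distribution *$\pi$-optimal* if its plan is $n^\pi$. In such a distribution, the assigned bands weakly increase with $\pi(j)$. Let $\Lambda_\pi(D)$ be the coefficient of this maximal power of $z$ in $D(p_\pi(z))$. It suffices to show that the functionals $\Lambda_\pi$ are independent. So fix $\pi_0$. We construct $D$ such that $\Lambda_\pi(D)\ne0$ exactly when $\pi=\pi_0$.

**Construction of $D$.** Write $n=n^{\pi_0}$. Each position $j$ meets at most two bands. Choose for it a *home* band $i$ with $n_{ji}\ge c/2$. Let $A_i$ be the set of positions with home $i$. Then
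$$\kappa L/2\le|A_i|\le5\kappa L,\qquad\pi_0(A_1)<\dots<\pi_0(A_m).$$
We fill each band $i$ with content $(n_{ji})_j$, in four stages.

1. Reserve $c$ *transit columns*. At most two positions $j\notin A_i$ have $n_{ji}>0$. Write each of them in band $i$ of $n_{ji}$ transit columns. Fill the other cells of band $i$ in these columns cyclically with the positions that meet only band $i$. Each of those is used at most $c/8$ times.

2. Reserve $c/8$ *test columns*. In each, fill band $i$ with an independent uniformly random subset of $A_i$ of the right size.

3. At least $3cL^{17}$ of the other columns have the same value of $r_i$. Put $3c$ copies of the small separator in band $i$ of these columns, on successive cyclic intervals of $L^4$ positions of $A_i$. The copies cover $A_i$, and each position lies in at most $c/(8L^{17})$ of them. In each copy use the delta function of the corresponding subtuple of $y_{\pi_0}$.

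4. Each $j\in A_i$ has remaining content between $c/8$ and $c+1$. Complete the band by Lemma 4.1.

Expanding the delta functions gives a linear combination $D$ of fillings of $\nu$. In each of them, the only $\pi_0$-optimal distribution assigns every cell to its own band. Hence $\Lambda_{\pi_0}(D)\ne0$.

We can choose the test columns to have the following property.

> (∗) Let $i\in[m]$, and let $S,X\subset[g]$ be disjoint, with $|S|\le5\kappa L$ and $|X|\le2$. Suppose that, for some $u$, the set $S$ contains some but not all of $A_u\setminus X$. Then some test column $C$ avoids $X$ and has $|C\cap S|\ne r_i(C)$.

Indeed, choose $x\in A_u\cap S$ and $x'\in A_u\setminus(S\cup X)$. With probability at least $1/(10\kappa)$, a test column contains $x$ and avoids $X\cup\{x'\}$. Replacing $x$ by $x'$ gives an equally likely column with a different count. So each test succeeds with probability at least $1/(10\kappa)$. All tests fail with probability at most $e^{-L^{25}/10}$, and there are only $e^{O(L^{24})}$ triples $(i,S,X)$.

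**The bands are forced.** Suppose $\Lambda_\pi(D)\ne0$. Then some filling in $D$ has a $\pi$-optimal distribution. In the plan $n^\pi$, let $S_i$ be the set of positions meeting only band $i$. Let $X_i$ be the set of other positions meeting band $i$. Then $0<|S_i|\le5\kappa L$ and $|X_i|\le2$.

In a column avoiding $X_i$, the cells assigned to $i$ are exactly those with entries in $S_i$. By (∗), $S_i$ is therefore a union of sets $A_u\setminus X_i$. The $S_i$ are disjoint and $|A_u|>4$, so no $u$ serves two values of $i$. Hence there is a permutation $\sigma$ of $[m]$ with $S_i=A_{\sigma(i)}\setminus X_i$. It follows that
$$\pi(A_{\sigma(1)})<\dots<\pi(A_{\sigma(m)}).\tag{6}$$

**The positions are forced.** Let $u=\sigma(i)$. In the filling just used, every non-transit column with $r_i(C)\ne r_u(C)$ has an entry in $X_i$. So there are at most $2(c+1)$ such columns. Also, at most $c/4$ of the copies in band $u$ involve a position in $X_i$. Thus one of the $3c$ copies avoids both these columns and $X_i$.

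In any $\pi$-optimal distribution of any filling in $D$, the cells of this copy are assigned to $i$, and no other cells of its columns are. So the value of its delta function at $y_\pi$ is a factor of $\Lambda_\pi(D)$. Therefore $\pi$ and $\pi_0$ agree somewhere on $A_u$.

This holds for every $u$, so (6) forces $\sigma$ to be the identity. Then, in each non-transit column, every $\pi$-optimal distribution assigns each cell to its own band. The value of every copy is now a factor of $\Lambda_\pi(D)$. The copies cover all positions, so $\pi=\pi_0$. ∎

## 5. Thick partitions

Let $\lambda$ be thick. Call a column *short* if its height is at most $H$, and *tall* otherwise. Let $A$ be the number of boxes in the tall columns of $\lambda$. Write $\sigma_N(\eta)$ for the number of boxes in the first $N$ columns of $\eta$.

For $|\eta|\le a^3$ we have
$$\dim S_\eta\mathbb C^a\le\prod_i\binom{\eta_i+a-1}{\eta_i}\le a^{4\sigma_a(\eta)}.\tag{7}$$
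Also $R(\lambda)\le K_{\lambda,(b^a)}\le\dim S_\lambda\mathbb C^a$.

A *brick* is a rectangle with $aH^2$ columns of one height $h\le H$. Every brick $\beta$ has $B(\beta)>0$. This is clear for $h=1$. For $h\ge2$, apply Lemma 4.3 with $T=H$, $M=hH^2$, $q_h=p^2$ and the other $q$'s equal to $1$. The separator has at most $a/2$ columns. Cover $hH^2$ positions by $h$ disjoint copies of it, and apply Lemmas 4.1 and 4.2.

Multiplication by a nonzero highest weight vector is injective in the domain $\operatorname{Sym}(S^aV)$. This is the standard semigroup property (see [BIP]). Consequently *removing the columns of a brick from a partition does not increase $B$*.

**Proposition 5.1.** *If $A\ge aH^3$, then $R(\lambda)\le B(\lambda)$.*

*Proof.* Remove bricks from $\lambda$ for as long as this is possible while leaving at least $a^2H$ boxes. Say that $aN$ boxes remain, so $aH\le N\le a^2$. Either $N\le2aH$, or the remaining short columns have at most $aH^4$ boxes. In both cases
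$$A\ge NH .$$

Some dyadic range of heights contains at least $NH/(2L)$ of the boxes in tall columns. Take groups of $\kappa c$ columns from this range and apply Lemma 4.4. Place the resulting separators on successive cyclic intervals of $[N]$, until $[N]$ is covered. Each position is covered at most twice. So at most $2(c+1)N$ boxes are used, and we do not run out of columns.

Add further tall columns until the total size lies between $5cN$ and $6cN$. By Lemma 4.1, they can be filled so that the total contents $d_j$ differ by at most $1$. We obtain an $N$-separator $\mathcal W(\nu,d)$ with $|\nu|\le6cN$.

Let $\mu$ consist of the remaining columns. Its first $N$ columns are either all tall, or include all its tall columns. The shape $\lambda-\mu$ consists of $\nu$ and bricks. Therefore
$$\sigma_N(\mu)\ge NH/2,\qquad\sigma_a(\lambda-\mu)\le6cN+aH\le7cN .$$

The entries of $a-d$ differ by at most $1$, so $K_{\mu,a-d}$ is the largest weight multiplicity of $S_\mu\mathbb C^N$. There are at most $a^{4N}$ weights, and $N!\le a^{2N}$. Lemma 4.2 gives
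$$B(\lambda)\ge a^{-6N}\dim S_\mu\mathbb C^N .$$

By the hook-content formula,
$$\frac{\dim S_\mu\mathbb C^N}{\dim S_\mu\mathbb C^a}=\prod_{(i,j)\in\mu}\frac{N+j-i}{a+j-i}\ge(3/2)^{\sigma_N(\mu)}\ge(3/2)^{NH/2}.$$
On the other hand, $S_\lambda\subset S_\mu\otimes S_{\lambda-\mu}$, so (7) gives
$$R(\lambda)\le a^{28cN}\dim S_\mu\mathbb C^a .$$
Since $H=L^{100}$ and $c=8L^{47}$, we have $(3/2)^{H/2}\ge a^{28c+6}$. The proposition follows. ∎

**Proposition 5.2.** *If $\lambda$ is thick and $A<aH^3$, then $R(\lambda)\le B(\lambda)$.*

*Proof.* Put $N_0=aH^4$. By (7),
$$R(\lambda)\le a^{4(aH+A)}\le2^{N_0}.$$

Let $m_h$ be the number of columns of $\lambda$ of height $h$. We apply Lemma 4.3 with $T=H$ and $M=4N_0$. Let $q_h$ be the largest power of $p$ not exceeding
$$\max\Big\{1,\ \min\Big(\frac{m_h}{aH^6},\frac a{H^5}\Big)\Big\}.$$
We must check that $\prod Q_i\ge4aH^7$.

Call row $i$ *long* if $2\le i\le H$ and $\lambda_i\ge Y/H$. For a long row, some $h\in[i,H]$ has $m_h\ge\lambda_i/(2H)$. Hence
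$$Q_i\ge\min\Big(\frac{2H\lambda_i}Y,\ \frac a{2H^{10}}\Big).\tag{8}$$
The rows below row $H$ contain at most $A\le\tau/2$ boxes. So $\lambda_2\ge w/(2H)$ and $\lambda_3\ge b/(4H)$, and rows $2$ and $3$ are long.

Suppose the second term is the minimum in (8) for $i=2$. Then
$$Q_2Q_3\ge\frac a{2H^{10}}\cdot\frac{H^{35}}2\ge4aH^7 .$$

Otherwise the first term is the minimum for every long row. Then $Q_2\ge w/Y$, and $Q_i\ge1+\lambda_i/Y$ for every long row. The other rows below the second contain at most $Y+A\le2Y$ boxes, so they contribute at most $e^2$ to $\Pi$. Thickness gives
$$\prod Q_i\ge e^{-2}\,w\Pi/Y\ge e^{-2}Y\ge4aH^7 .$$

We thus obtain a $4N_0$-separator on $H^2$ positions with at most $8a/H$ columns. Since $16aH^5(q_h-1)\le m_h$, we can reserve columns of $\lambda$ for $2aH^2$ copies of it. They contain at most $16a^2H^2$ boxes.

Remove bricks from the unreserved columns until $aN$ boxes remain, with $N_0\le N\le2N_0$. This is possible because a brick has at most $aH^3$ boxes, and at most $16a^2H^2+A+aH^4\le aN_0$ boxes cannot be removed.

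Cover $[N]$ by reserved copies, with each position covered at most twice. This gives a $4N_0$-separator with all $d_j\le16a/H\le a/2$. The remaining columns have heights at most $a\le N/2$, so Lemma 4.1 fills them with content $a-d$. By Lemma 4.2,
$$B(\lambda)\ge\binom{4N_0}N\ge2^{N_0}\ge R(\lambda).\qquad∎$$

Propositions 3.4, 5.1 and 5.2 cover every $\lambda$ satisfying the standing assumptions of §2. This proves Theorem A. ∎
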